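\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\uu}{\underline{u}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{exam}[prop]{Example}
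\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\title[Complete Calabi--Yau metrics]{Complete Calabi--Yau metrics for a class of affine varieties with maximal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complete Ricci flat K\"ahler metrics on affine log Calabi--Yau manifolds whose boundary may be maximally degenerate. A metric exists whenever regular functions, symmetrized under a finite group, grow at comparable rates in all directions of the essential skeleton. We verify this condition for hypersurfaces $z_0\dots z_n=f(z)$ with $f$ symmetric of degree at most $n$, and obtain metrics of holonomy $\SU(n)$. We also verify it, without symmetry, for the complement of any log canonical anticanonical divisor in a birationally superrigid Fano manifold of index one. This solves the Tian--Yau problem for all such pairs.
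\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Consider the affine hypersurface
\begin{equation}
  M:=\{z_0z_1\dots z_n=f(z)\}\subset\C^{n+1},\tag{$\star$}
\end{equation}
where $n\ge2$ and $f$ is a polynomial of degree $d$ with $1\le d\le n$. If $M$ is smooth, the Poincar\'e residue is a nowhere vanishing holomorphic $n$-form $\Omega$ on $M$. A K\"ahler form $\om$ with $\om^n=i^{n^2}\Omega\wedge\overline\Omega$ is Ricci flat, and we call it a \emph{Calabi--Yau metric}. Deciding whether a complete one exists is an instance of the \emph{Tian--Yau problem}~\cite{Yau,TY}, which asks this question for complements of singular anticanonical divisors; see~\cite{CL}. In this paper we treat the problem when the divisor at infinity is allowed to be as degenerate as possible.

The degeneracy is measured as follows. Let $M$ be a smooth affine variety of dimension $n$ with a \emph{log volume form} $\Omega$, that is, a nowhere vanishing regular $n$-form with at most simple poles along the boundary of a simple normal crossing (snc) compactification. The polar divisor of $\Omega$ determines a cone complex $\Sk(M)$ of valuations, the \emph{essential skeleton}~\cite{KS,MN}. Its dimension $k$ is the largest number of polar components through one point, and $M$ has \emph{maximal boundary} if $k=n$. This is the case for~($\star$).

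Tian and Yau~\cite{TY} solved the problem for a smooth divisor in a Fano manifold, where $k=1$. Collins and Li~\cite{CL} solved it for two proportional ample components, where $k=2<n$. For snc divisors with $k<n$ ample components, the expected leading term of the potential was found in~\cite{CTY,CFT25}. Maximal boundary lies outside this program. There, complete metrics are known on surfaces and on hyperk\"ahler manifolds such as character varieties, see~\cite{BB,Hein}. To our knowledge no example with holonomy $\SU(n)$, $n\ge3$, was known.

We obtain such examples in every dimension.
\begin{thmA}
  Suppose that $f$ is symmetric and admissible, and that the hypersurface~$(\star)$ is smooth. Then $M$ carries a complete Calabi--Yau metric. Its balls of radius $t\ge1$ about a fixed point have volume comparable to $t^n$, and its holonomy group is $\SU(n)$ if $n\ge3$.
\end{thmA}
Here \emph{symmetric} means invariant under permutations of the variables. Adapting a definition from~\cite{HJMM}, we call $f$ \emph{admissible} if its top degree part $f_d$ restricts to a nonzero form with smooth zero scheme on every coordinate subspace of $\P^n$. The Markov--Hurwitz varieties, with $f=z_0^2+\dots+z_n^2+c$ and $c$ general, are examples.

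\smallskip
Theorem~A follows from a general criterion. Let $G$ be a finite, possibly trivial, group of automorphisms of $M$ preserving $i^{n^2}\Omega\wedge\overline\Omega$. Write $\deg\theta$ for the largest order of a pole of $\theta\in\cO(M)$ at infinity, and $|v|$ for the sum of the weights of $v\in\Sk(M)$, see~\S\ref{sec:skel}. We say that $M$ is \emph{$G$-acute} if there is $c>0$ such that
\begin{equation}
  \max_{g\in G}\,\bigl(-v(\theta\circ g)\bigr)\ge c\,|v|\deg\theta\tag{$\dagger$}
\end{equation}
for all $v\in\Sk(M)$ and all nonzero $\theta\in\cO(M)$. The name is borrowed from the strongly acute pairs of convex cones in~\cite{CFT26}.
\begin{thmB}
  Let $M\subset\C^N$ be a smooth connected affine variety with a log volume form, such that $k\ge1$. If $M$ is $G$-acute, then it carries a complete $G$-invariant Calabi--Yau metric $\om=dd^cu$. Outside a compact set, $u$ is comparable to $(\log|z|)^{1+k/n}$, and balls of radius $t\ge1$ about a fixed point have volume comparable to $t^{2nk/(n+k)}$.
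\end{thmB}
Condition~($\dagger$) is trivially satisfied by the complement of a smooth ample anticanonical divisor, so we recover the existence theorem of~\cite{TY} in that case. Our interest is in $k\ge2$.

Birational geometry provides examples with trivial $G$. A Fano manifold $Y$ with $\Pic Y=\Z K_Y$ is \emph{birationally superrigid} if the pair $(Y,\frac1m\cM)$ is canonical for every linear system $\cM\subset|-mK_Y|$ without fixed components. All smooth hypersurfaces of degree $n+1$ in $\P^{n+1}$, $n\ge3$, have this property~\cite{IM,dF,Kol}.
\begin{corC}
  Let $Y$ be a birationally superrigid Fano manifold with $\Pic Y=\Z K_Y$, and let $B\in|-K_Y|$ be any divisor such that $(Y,B)$ is log canonical. Then $Y\setminus B$ carries a complete Calabi--Yau metric.
\end{corC}
For instance, this applies to every log canonical hyperplane section of a smooth quartic threefold. Maximal boundary occurs in all dimensions $n\ge3$, see Example~\ref{exam:cusp}. A link between superrigidity and canonical metrics on $Y$ itself was suggested by Odaka and Okada~\cite{OO}.

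We do not settle the Tian--Yau problem for all pairs. Condition~($\dagger$) is not necessary, as the torus with trivial $G$ shows, and we do not know whether the symmetry of $f$ can be dropped in Theorem~A. Nor do we identify the tangent cones at infinity.

\subsection*{Strategy}
Our starting point is an idea of Hultgren, Jonsson, Mazzon and McCleerey~\cite{HJMM}, who extended work of Li~\cite{LiFermat} on degenerations of compact Calabi--Yau hypersurfaces. They study the Monge--Amp\`ere equation through the pairing between the skeleton and the exponents of monomials. For general data this pairing does not reflect the geometry. For symmetric data, however, a rearrangement argument forces each extremal pair into matching faces, and there the pairing gives the right answer.

We apply this idea to the cone $\Sk(M)$. The order of growth of a polynomial along a valuation cannot be read off from its monomials, since leading terms may cancel on $M$. The same rearrangement shows that no cancellation occurs at the point of an $S_{n+1}$-orbit where the pairing is largest. This gives~($\dagger$) for the hypersurfaces~($\star$).

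The next step in~\cite{HJMM} is to solve a tropical equation variationally, and to lift the solution. On a noncompact cone the corresponding problem need not be convex~\cite{CFT26}, and gluing along all the strata of the boundary would be difficult. We avoid both issues by showing that~($\dagger$) implies a Harnack inequality for invariant plurisubharmonic (psh) functions, valid outside a set of exponentially small volume. Such a function is then described, up to constants, by its maxima on the sets $\{|z|\le e^r\}$. Comparing Monge--Amp\`ere masses determines how these maxima grow. We thereby obtain uniform $C^0$ bounds for the solutions of the Dirichlet problem on an exhaustion of $M$, and a gradient estimate shows that the limit is complete.

\subsection*{Structure}
We fix the setup in~\S\ref{sec:setup} and prove the Harnack inequality in~\S\ref{sec:harnack}. The $C^0$ estimates occupy~\S\ref{sec:dirichlet}, and Theorem~B is proved in~\S\ref{sec:limit}. We deduce Theorem~A in~\S\ref{sec:hyp} and Corollary~C in~\S\ref{sec:rigid}.

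\subsection*{Notation}
We set $dd^c=\frac i{2\pi}\partial\overline\partial$ and $\MA(u)=(dd^cu)^n$. For $y\in\R^n$ we write $|y|=\sum|y_i|$, and vectors are ordered coordinatewise. The letters $c$, $C$ denote positive constants that may change from line to line, and $a\approx b$ means $cb\le a\le Cb$.

\section{Log Calabi--Yau setup}\label{sec:setup}
In \S\S\ref{sec:setup}--\ref{sec:limit}, $M$, $\Omega$ and $G$ are as in Theorem~B. We write
\[
  \mu:=i^{n^2}\Omega\wedge\overline\Omega
  \quad\text{and}\quad
  \alpha:=1+\frac kn.
\]

\subsection{The essential skeleton}\label{sec:skel}
Let $X$ be a projective snc compactification of $M$, with boundary $D=\sum D_i$. By a \emph{chart} we mean holomorphic coordinates $z_1,\dots,z_n$ near a closed polydisc of radius $3$ in $X$, in which $D=\{z_1\dots z_p=0\}$. An index $i\le p$ is \emph{essential} if $\Omega$ has a pole along $\{z_i=0\}$.

In a chart, any $\theta\in\cO(M)$ has a Laurent expansion $\theta=\sum_\beta\theta_\beta z^\beta$. A vector $y\in\R_{\ge0}^n$ supported on the essential indices defines a valuation
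\[
  v_y(\theta):=\min\{\langle\beta,y\rangle\mid\theta_\beta\ne0\},
\]
and we set $|v_y|:=|y|$. These valuations form $\Sk(M)$, a finite union of simplicial cones, on each of which $v\mapsto v(\theta)$ is continuous. We let $\deg\theta\ge0$ be the largest order of a pole of $\theta$ along the $D_i$.

The set $\Sk(M)$ is independent of $X$, while $|v|$ and $\deg\theta$ change by bounded factors when $X$ is changed. Thus~($\dagger$) does not depend on $X$.

\subsection{Growth of functions and of volume}
By equivariant resolution of singularities we may assume that $G$ acts on $X$, and that there is an effective $G$-invariant ample divisor $A$ with support $D$. Choose an invariant metric on $\cO(A)$ whose curvature form $\om_0$ is K\"ahler, and set $\rho:=-\log|s_A|^2$, normalized so that $\rho\ge1$. Then $dd^c\rho=\om_0$ on $M$, and $\rho\approx\log|z|$ outside a compact subset of $M\subset\C^N$.

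In a chart, $\mu$ is bounded by a constant times $\prod|z_i|^{-2}$ times Lebesgue measure, the product being over the essential indices. The reverse bound holds when all $i\le p$ are essential. It follows that
\begin{equation}\label{equ:vol}
  e^{-C\rho}\om_0^n\le\mu\le Ce^\rho\om_0^n,
  \quad\text{and}\quad
  \mu(\{\rho\le r\})\approx r^k\ \text{for large $r$}.
\end{equation}

For $m\ge0$, let $V_m\subset\cO(M)$ be the finite-dimensional space of functions with $\divi\theta+mA\ge0$, and put $V_{-1}=0$. Every $\theta$ lies in $V_{\deg\theta}$, and $|\theta|^2=O(e^{m\rho})$ for $\theta\in V_m$. Given a continuous function $u$ on $M$, we write
\[
  S_u(r):=\max_{\{\rho\le r\}}u,
  \quad\text{and we set}\quad
  \Sigma_r:=\{r\le\rho\le2r\}.
\]

\subsection{Tools from pluripotential theory}
We use the following standard results; see~\cite{GZ} for (P1)--(P3), and~\cite{Dem} for~(P4).
\begin{itemize}
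\item[(P1)] (Bedford--Taylor.) Let $u,w$ be continuous psh functions on $M$, and $O\Subset M$ an open set with $u\ge w$ on $\partial O$. Then the mass of $\MA(w)$ on $O\cap\{u<w\}$ is at most that of $\MA(u)$. If $\MA(u)\le\MA(w)$ on $O$, then $u\ge w$ on $O$.
\item[(P2)] (Skoda, H\"ormander, Tian.) There are $\kappa,C>0$ with $\int_Xe^{-\kappa(\psi-\sup\psi)}\om_0^n\le C$ for all $\om_0$-psh functions $\psi$. Likewise, given a compact family of nonzero holomorphic functions $h$ on a domain, $|h|^{-2\kappa}$ is locally uniformly integrable for some $\kappa>0$.
\item[(P3)] (Ko{\l}odziej.) If $h\ge0$ lies in $L^q(\om_0^n)$, $q>1$, and $\int h\,\om_0^n=\int\om_0^n$, then there is a continuous $\om_0$-psh function $\psi$ with $(\om_0+dd^c\psi)^n=h\,\om_0^n$ and $-C\le\psi\le0$. Here $C$ depends only on $q$ and on a bound for $\|h\|_q$.
\item[(P4)] (Ohsawa--Takegoshi, Demailly.) There are $m_0\in\N$ and $C>0$ with the following property. If $\psi$ is a continuous $\om_0$-psh function, $u=\rho+\psi$, $m\ge1$ and $\xi\in M$, then there is $\theta\in V_{m+m_0}$ such that $|\theta|^2e^{-mu-m_0\rho}$ equals $1$ at $\xi$ and has integral at most $C$ with respect to $\om_0^n$.
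\end{itemize}
We also glue psh functions in the usual way: if $u\le w$ on $\partial O$, then the function equal to $\max\{u,w\}$ on $O$ and to $w$ elsewhere is psh.

\section{A Harnack inequality}\label{sec:harnack}
This is the only section in the proof of Theorem~B where~($\dagger$) is used directly. We first treat regular functions of bounded degree, and then approximate. Estimates on logarithmic boxes of the kind below play a similar role in~\cite{LiSkoda}.

\subsection{Estimates in a chart}
Fix a chart. For $y\in\N^p\times\{0\}\subset\R^n$, consider the box
\[
  Q_y:=\{e^{-y_i-1}\le|z_i|^2\le e^{-y_i}\ \text{for $i\le p$},\ \ |z_i|\le1\ \text{for $i>p$}\}.
\]
Write $y=y'+y''$, where $y'$ is the part supported on the essential indices. Then $\mu(Q_y)\le Ce^{-|y''|}$, and $\rho\approx1+|y|$ on $Q_y$.
\begin{lem}\label{lem:chart}
  For each $m$ there are a finite set $\Gamma\subset\Z^n$ and constants $\kappa,C>0$ such that the following holds for all $\theta\in V_m$, where $\|\theta\|_y:=\max_{\beta\in\Gamma}|\theta_\beta|e^{-\langle\beta,y\rangle/2}$.
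  \begin{itemize}
  \item[(i)] If $\theta_\beta\ne0$, then $\theta_{\beta'}\ne0$ for some $\beta'\in\Gamma$ with $\beta'\le\beta$.
  \item[(ii)] For all $y$ and $t\ge0$ we have $\mu(Q_y\cap\{|\theta|^2<e^{-t}\|\theta\|_y^2\})\le Ce^{-\kappa t}$.
  \end{itemize}
\end{lem}
\begin{proof}
  Choose $b\in\N^p\times\{0\}$ such that $z^b\theta$ is holomorphic for all $\theta\in V_m$, and consider only exponents $\beta\ge-b$. Let $K_\beta\subset V_m$ be the subspace where $\theta_{\beta'}=0$ for all $\beta'\le\beta$. For each $j\le\dim V_m$, the set $\{\beta\mid\dim K_\beta\le j\}$ is stable under increasing $\beta$. By Dickson's lemma it has finitely many minimal elements. Let $\Gamma$ consist of all exponents lying below one of these.

  For any $\beta$ there is then $\beta_0\in\Gamma$ with $\beta_0\le\beta$ and $K_{\beta_0}=K_\beta$. The functional $\theta\mapsto\theta_\beta$ vanishes on $K_{\beta_0}$, so the Cauchy estimates give, for a fixed norm on $V_m$,
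  \begin{equation}\label{equ:dickson}
    |\theta_\beta|\le C3^{-|\beta+b|}\dist(\theta,K_{\beta_0})
    \le C3^{-|\beta+b|}\max_{\beta'\in\Gamma,\ \beta'\le\beta}|\theta_{\beta'}|.
  \end{equation}
  The constants are uniform since $\Gamma$ is finite. This proves~(i).

  For $\theta\ne0$, set $h(z):=z^b\theta(e^{-y_1/2}z_1,\dots,e^{-y_n/2}z_n)/\|\theta\|_y$. By~\eqref{equ:dickson}, $h$ is uniformly bounded on the polydisc of radius $2$. One of its Taylor coefficients, taken from a fixed finite list, has modulus $1$. Thus $h$ stays in a compact family of nonzero functions. The pullback of $\mu|_{Q_y}$ under the rescaling is bounded by a fixed multiple of Lebesgue measure, so~(ii) follows from~(P2).
\end{proof}

\subsection{Regular functions}
\begin{prop}\label{prop:remez}
  There is $c_0\in(0,1]$ with the following property. For each $m$ there is $\gamma>0$ such that, for all large $r$ and all $\theta\in V_m$, the inequality
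  \[
    \max_{g\in G}|\theta\circ g|^2\ge e^{-r}\max_{\{\rho\le c_0r\}}|\theta|^2
  \]
  holds on $\Sigma_r$ outside a set of $\mu$-measure at most $e^{-\gamma r}$.
\end{prop}
It is important that $c_0$ does not depend on $m$.
\begin{proof}
  Cover $X$ by the unit polydiscs of finitely many charts. Then $\Sigma_r$ is covered by $O(r^n)$ boxes $Q_y$, all with $|y|\ge2c'r$, where $c'>0$ is independent of $m$. Set $c_0:=\min\{1,cc'\}$, with $c$ as in~($\dagger$). Choose $\e=\e(m)\in(0,c')$ so small that $\|\theta\|_y^2\ge e^{-r/4}\|\theta\|_{y'}^2$ whenever $|y''|\le\e r$. The boxes with $|y''|>\e r$ have total measure $O(r^ne^{-\e r})$, and we discard them.

  Consider one of the remaining boxes, so that $|y'|\ge c'r$. We claim that
  \begin{equation}\label{equ:claim}
    \max_{\{\rho\le c_0r\}}|\theta|\le C\max_{g\in G}\|\theta\circ g\|_{y'},
  \end{equation}
  with $C=C(m)$. For $0\le\ell\le m$, let $W_\ell\subset V_m$ be the subspace defined by the equations $(\theta\circ g)_\beta=0$, where $g\in G$ and $\beta\in\Gamma$ satisfies $-\langle\beta,y'\rangle\ge c_0\ell r$. If $\theta\in W_\ell$ is nonzero, then Lemma~\ref{lem:chart}(i) shows that $-v_{y'}(\theta\circ g)<c_0\ell r$ for all $g$, and~($\dagger$) gives $\deg\theta<\ell$. Hence $W_\ell\subset V_{\ell-1}$. As only finitely many systems of equations can occur, we get
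  \[
    \dist(\theta,V_{\ell-1})\le\dist(\theta,W_\ell)\le Ce^{-c_0\ell r/2}\max_{g\in G}\|\theta\circ g\|_{y'}
  \]
  for all $\theta\in V_m$, where distances refer to a fixed Hermitian norm. Decompose $\theta=\sum_{\ell=0}^m\theta^{(\ell)}$ with $\theta^{(\ell)}\in V_\ell\cap V_{\ell-1}^\perp$. Then $|\theta^{(\ell)}|\le Ce^{\ell\rho/2}\dist(\theta,V_{\ell-1})$, and~\eqref{equ:claim} follows.

  Now apply Lemma~\ref{lem:chart}(ii), with $t=r/2$, to the function $\theta\circ g$ that realizes the maximum in~\eqref{equ:claim}. For large $r$, the desired inequality holds on $Q_y$ outside a set of measure $Ce^{-\kappa r/2}$. Summing over the boxes completes the proof.
\end{proof}

\subsection{Plurisubharmonic functions}
\begin{thm}\label{thm:harnack}
  For each $\delta\in(0,1)$ there are $\gamma,r_\delta>0$ with the following property. Let $u$ be a continuous $G$-invariant psh function on $M$, let $r\ge r_\delta$, and suppose that $S_u(4r)\le S_u(c_0r)+H$, where $H>0$. Then
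  \[
    u\ge S_u(c_0r)-\delta H
  \]
  on $\Sigma_r$ outside a set of $\mu$-measure at most $e^{-\gamma r}$.
\end{thm}
\begin{proof}
  We may assume $S_u(c_0r)=0$ and $H=r$. Let $\tilde u$ equal $\max\{u,\rho-3r\}$ on $\{\rho<4r\}$ and $\rho-3r$ elsewhere. Then $\tilde u-\rho$ is a continuous invariant $\om_0$-psh function on $X$. Pick $\xi\in\{\rho\le c_0r\}$ with $u(\xi)=0$, and fix $m\ge(2m_0+4)/\delta$. By~(P4) there is $\theta\in V_{m+m_0}$ with
  \[
    |\theta(\xi)|\ge1
    \quad\text{and}\quad
    \int|\theta|^2e^{-m\tilde u-m_0\rho}\om_0^n\le C.
  \]
  The same integral bound holds for each $\theta\circ g$. By~\eqref{equ:vol} and Chebyshev's inequality,
  \[
    \max_{g\in G}|\theta\circ g|^2\le e^{m\tilde u+(2m_0+3)r}
  \]
  on $\Sigma_r$ outside a set of measure $Ce^{-r}$. By Proposition~\ref{prop:remez}, the left-hand side is at least $e^{-r}$ outside another exponentially small set. Off these two sets we get $\tilde u\ge-\delta r$. Since $\rho-3r\le-r$ on $\Sigma_r$, we also have $u=\tilde u$ there.
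\end{proof}

\section{The Dirichlet problem on large domains}\label{sec:dirichlet}
We now solve $\MA(u)=\mu$ on an exhaustion of $M$, and prove that the normalized solutions are uniformly comparable to $\rho^\alpha$.

\subsection{A subsolution}
\begin{lem}\label{lem:sub}
  There is a smooth $G$-invariant strictly psh function $\uu\approx\rho^\alpha$ on $M$ such that $\MA(\uu)\ge\mu$ and $d\uu\wedge d^c\uu\wedge(dd^c\uu)^{n-1}\le e^{C\rho}\mu$.
\end{lem}
\begin{proof}
  Let $x_i:=-\log|s_{D_i}|^2\ge0$, for smooth metrics on the $\cO(D_i)$. If $L$ is large, the functions $x_i+L\rho$ are psh and comparable to $\rho$. The function $w:=\rho^\alpha+\sum_i(x_i+L\rho)^\alpha$ therefore satisfies
  \[
    dd^cw\ge c\rho^{\alpha-1}\Bigl(\om_0+\rho^{-1}\sum_idx_i\wedge d^cx_i\Bigr).
  \]
  In a chart, the form in parentheses dominates a fixed multiple of $\om_0+\rho^{-1}\sum i\,dz_j\wedge d\bar z_j/|z_j|^2$, the sum being over the essential indices. There are at most $k$ of these, so $\MA(w)\ge c\rho^{n(\alpha-1)-k}\mu=c\mu$. Take for $\uu$ a large multiple of $\sum_gw\circ g$. The last inequality in the lemma follows from~\eqref{equ:vol}, since the first two derivatives of $\uu$ with respect to $\om_0$ are $O(e^{C\rho})$.
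\end{proof}

Let $R$ be a large number such that $R^\alpha$ is a regular value of $\uu$, and set $M_R:=\{\uu<R^\alpha\}$. Since $\uu$ is a subsolution, the problem
\[
  \MA(u)=\mu\ \text{ on $M_R$},\qquad u=R^\alpha\ \text{ on $\partial M_R$}
\]
has a strictly psh solution that is smooth up to the boundary~\cite{CKNS,GL}. By~(P1) the solution is unique, hence $G$-invariant, and it lies between $\uu$ and $R^\alpha$. Extending it by $\uu$ outside $M_R$, we obtain a continuous psh function on $M$ with Monge--Amp\`ere measure at least $\mu$.

Fix $r_*$ such that $\{\rho<r_*\}\ne\emptyset$. Let $u_R$ be the extended solution minus the positive constant that makes $S_{u_R}(r_*)=0$. In the rest of this section we write $u=u_R$ and $S=S_{u_R}$, and all constants are independent of $R$. By construction,
\begin{equation}\label{equ:top}
  S(r)\le C_0r^\alpha\quad\text{for $r\ge R$}.
\end{equation}

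\subsection{Growth of the maximum}
\begin{lem}\label{lem:lower}
  There are $c_1,r_1>0$ such that $S(r)\ge c_1r^\alpha$ for $r\ge r_1$.
\end{lem}
\begin{proof}
  Fix $L\ge2/\kappa$, with $\kappa$ as in~(P2). For large $r$, set $\lambda:=S((L+1)r)/r$, which is positive by the maximum principle. Let $\tilde u$ equal $\max\{u,\lambda(\rho-Lr)\}$ on $\{\rho<(L+1)r\}$ and $\lambda(\rho-Lr)$ elsewhere. Then $\psi:=\lambda^{-1}\tilde u-\rho$ is $\om_0$-psh on $X$, and $\sup\psi\ge-r_*$. By~(P2) and~\eqref{equ:vol},
  \[
    \mu(\{\rho<r\}\cap\{\psi\le-Lr\})\le Ce^{r-\kappa Lr}\le1.
  \]
  On the rest of $\{\rho<r\}$, which is open, we have $\tilde u=u$. The total mass of $\MA(\tilde u)$ is $\lambda^n\int\om_0^n$, so $\lambda^n\ge cr^k$. Thus $S((L+1)r)\ge cr^\alpha$.
\end{proof}
Since $\rho\approx R$ on $\partial M_R$, and $u$ is constant there and maximal over $\overline M_R$, we get
\begin{equation}\label{equ:bdry}
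  u\ge c_2R^\alpha\quad\text{and}\quad\rho\le C_1R\qquad\text{on $\partial M_R$}.
\end{equation}

The next result is the main estimate. It carries the bound~\eqref{equ:top} from the scale $R$ down to a fixed scale.
\begin{prop}\label{prop:upper}
  There are $\Lambda,r_2>0$ such that $S(r)\le\Lambda r^\alpha$ for $r\ge r_2$.
\end{prop}
\begin{proof}
  Fix $\e>0$ with $4\e\le c_0c_1^{1/\alpha}$ and $\e C_0^{1-1/\alpha}C_1\le c_2$. Let $\Lambda>C_0$ be a constant to be determined, and choose $\delta\in(0,1)$ with $4^\alpha\delta\Lambda\le c_1c_0^\alpha/2$. Let $\gamma$ and $r_\delta$ be given by Theorem~\ref{thm:harnack}, and take $r_2\ge\max\{r_*,r_1,r_\delta\}$ so large that $\sum_{j\ge0}e^{-\gamma2^jr_2}\le1$.

  Suppose the conclusion fails, and let $t\ge r_2$ be the supremum of all $r$ with $S(r)\ge\Lambda r^\alpha$. By~\eqref{equ:top} we have $t\le R$. Since $S$ is nondecreasing,
  \begin{equation}\label{equ:t}
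    \Lambda t^\alpha\le S(t)\le C_0R^\alpha.
  \end{equation}
  If $r\ge t/c_0$, then $S(4r)\le\Lambda(4r)^\alpha$ and $S(c_0r)\ge\max\{\Lambda t^\alpha,c_1c_0^\alpha r^\alpha\}$. Apply Theorem~\ref{thm:harnack} with $H=\Lambda(4r)^\alpha$. By the choice of $\delta$,
  \begin{equation}\label{equ:half}
    u\ge\tfrac12S(c_0r)\quad\text{on $\Sigma_r$, outside a set of measure $e^{-\gamma r}$}.
  \end{equation}
  Set $\lambda:=\e(\Lambda t^\alpha)^{1-1/\alpha}$. A weighted geometric mean of the two lower bounds for $S(c_0r)$ gives $\frac12S(c_0r)\ge2\lambda r$, which is at least $\lambda\rho$ on $\Sigma_r$. Summing over $r=2^jt/c_0$, we see that the open set $O:=M_R\cap\{u<\lambda\rho\}$ satisfies
  \[
    \mu(O)\le\mu(\{\rho\le t/c_0\})+1\le Ct^k.
  \]

  On the other hand, $u\ge\lambda\rho$ on $\partial M_R$ by~\eqref{equ:bdry},~\eqref{equ:t} and the choice of $\e$. Also, $O$ contains $\{\rho\le r_*\}$. Hence~(P1) gives
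  \[
    \mu(O)\ge\lambda^n\int_{\{\rho\le r_*\}}\om_0^n=c\,\Lambda^{n(1-1/\alpha)}t^k.
  \]
  The constants $c$ and $C$ in the last two displays do not depend on $\Lambda$. For large $\Lambda$ this is a contradiction.
\end{proof}

\subsection{A pointwise lower bound}
\begin{prop}\label{prop:proper}
  For all large $R$ we have $c\rho^\alpha-C\le u_R\le C\rho^\alpha$ on $M_R$.
\end{prop}
\begin{proof}
  The upper bound follows from Proposition~\ref{prop:upper}. The same proposition shows that~\eqref{equ:half} holds for all $r\ge r_2/c_0$. In view of Lemma~\ref{lem:lower} and~\eqref{equ:bdry}, and since $\alpha>1$, there is $\e>0$ such that $w:=\rho+\e\uu$ has the following properties: $u\ge w$ on $\partial M_R$ for large $R$, and $u\ge w$ on $\Sigma_r$ outside a set of measure $e^{-\gamma r}$ for large $r$.

  For $s\ge0$ put $E:=M_R\cap\{u<w-s\}$. We claim that, for some $s$ independent of $R$,
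  \begin{equation}\label{equ:small}
    \int_Ee^{\gamma\rho/4}d\mu\le\int_X\om_0^n.
  \end{equation}
  Indeed, the contribution of $\Sigma_r$ is at most $e^{-\gamma r/2}$, so that of $\{\rho\ge r_3\}$ is small when $r_3$ is large. The psh functions $u_R$ are locally uniformly bounded above and have maximum $0$ on $\{\rho\le r_*\}$. They are therefore bounded in $L^1_{\mathrm{loc}}(M)$, and the contribution of $\{\rho\le r_3\}$ tends to zero as $s\to\infty$, uniformly in $R$.

  Write $\mu|_E=h\,\om_0^n$. By~\eqref{equ:vol} and~\eqref{equ:small}, $h$ is uniformly bounded in $L^{1+\gamma/4}$, and $\int h\,\om_0^n\le\int\om_0^n$. After adding a nonnegative constant to $h$, we get from~(P3) an $\om_0$-psh function $\psi$ with $-C\le\psi\le0$ and $\MA(\rho+\psi)\ge\mu$ on $E$. The psh function $w-s+\psi$ is at most $u$ on $\partial E$, and its Monge--Amp\`ere measure dominates $\mu=\MA(u)$ on $E$. By~(P1), $u\ge w-s-C$ on $E$, and hence on $M_R$.
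\end{proof}

\section{Solution to the complex Monge--Amp\`ere equation}\label{sec:limit}
It remains to let $R\to\infty$. Both the higher order estimates and completeness come from a gradient estimate in the spirit of Cheng and Yau~\cite{CY}.

\subsection{The gradient estimate}
Write $U:=u_R-\min_{\overline M_R}u_R+1$. We compute with respect to the Ricci flat metric $g_{i\bar j}=U_{i\bar j}$ on $M_R$, a constant multiple of $dd^cu_R$. Set $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $Q:=g^{i\bar j}U_iU_{\bar j}$.
\begin{lem}\label{lem:grad}
  We have $Q\le(n+2)Ue^{U/a}$ on $M_R$, where $a=cR^{\alpha-1}$.
\end{lem}
\begin{proof}
  On $\partial M_R$ we have $dU=\tau\,d\uu$ with $0\le\tau\le1$, because the solution of the Dirichlet problem lies between $\uu$ and $R^\alpha$. On the complex tangent space of $\partial M_R$, it follows that $dd^cU=\tau\,dd^c\uu$. By Lemma~\ref{lem:sub},
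  \[
    Q=\frac{n\,dU\wedge d^cU\wedge(dd^cU)^{n-1}}\mu
    =\tau^{n+1}\,\frac{n\,d\uu\wedge d^c\uu\wedge(dd^c\uu)^{n-1}}\mu\le e^{C_2R}
  \]
  on $\partial M_R$. With $a:=c_2R^{\alpha-1}/C_2$, \eqref{equ:bdry} shows that $QU^{-1}e^{-U/a}\le1$ there.

  Set $\chi(U):=\log U+U/a$, and suppose that $\log Q-\chi(U)$ has an interior maximum. In normal coordinates at that point,
  \[
    \sum_jU_{ij}U_{\bar j}+U_i=Q_i=Q\chi'U_i,
    \quad\text{so that}\quad
    \sum_{i,j}|U_{ij}|^2\ge(Q\chi'-1)^2.
  \]
  Since $\Delta U=n$ and the Ricci curvature vanishes, Bochner's formula reads $\Delta Q=\sum|U_{ij}|^2+n$. Hence
  \[
    0\ge\Delta(\log Q-\chi(U))
    \ge\frac{(Q\chi'-1)^2+n}Q-Q\chi'^2-n\chi'-\chi''Q
    \ge-(n+2)\chi'+\frac Q{U^2}.
  \]
  Thus $Q\le(n+2)U(1+U/a)\le(n+2)Ue^{U/a}$ at the maximum, and the lemma follows.
\end{proof}

\subsection{Existence and completeness}
\begin{proof}[Proof of Theorem~B]
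  Let $K\subset M$ be compact. By Proposition~\ref{prop:proper}, $U$ is uniformly bounded on $K$. By Lemma~\ref{lem:grad}, $\sqrt U$ is uniformly Lipschitz on $\{U\le a\}$, and $a\to\infty$. Hence, for large $R$, $U$ is uniformly bounded on the unit balls centered in $K$. By Proposition~\ref{prop:proper} again, these balls stay in a fixed compact subset of $M$, which is contained in $M_R$.

  The coordinate functions of $\C^N$ are thus uniformly bounded harmonic functions on relatively compact Ricci flat unit balls. By the gradient estimate of~\cite{CY}, their gradients are uniformly bounded on $K$. This means that $dd^cu_R\ge c\,\om_0$ on $K$, and the equation gives $dd^cu_R\le C\om_0$. The complex Evans--Krylov estimate~\cite{TWWY} and Schauder theory now bound all derivatives of $u_R$ locally.

  A subsequence converges smoothly on compact sets to a $G$-invariant strictly psh function $u$ with
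  \[
    \MA(u)=\mu,\qquad c\rho^\alpha-C\le u\le C\rho^\alpha,\qquad|\nabla u|^2\le C(u+C).
  \]
  Then $\sqrt{u+C}$ is a proper Lipschitz function for $\om:=dd^cu$, so $\om$ is complete.

  It remains to estimate volumes. The ball $B(o,t)$ lies in $\{\rho\le Ct^{2/\alpha}\}$, so its volume is at most $Ct^{2k/\alpha}$, and $2k/\alpha=2nk/(n+k)$.

  For the lower bound, take a chart with $p=k$ in which all $i\le k$ are essential, and write its coordinates as $(z,z')\in\C^k\times\C^{n-k}$. Let $r$ be large. Given $y\in[r,2r]^k$, angles $\phi\in(\R/2\pi\Z)^k$ and $z'$ in the unit polydisc, consider the path
  \[
    \sigma\mapsto\bigl(e^{-\sigma y_1/2+i\phi_1},\dots,e^{-\sigma y_k/2+i\phi_k},z'\bigr),\qquad\sigma\ge0.
  \]
  Let $F(\sigma)$ be the average over $\phi$ of $u$ along this path. The path extends holomorphically to complex $\sigma$, and the imaginary part of $\sigma$ only shifts $\phi$. The average squared speed is therefore a constant times $F''(\sigma)$.

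  As $F$ is convex and $|F(\sigma)|\le C(1+\sigma r)^\alpha$, we have $\int_s^{2s}F''\le C(sr)^\alpha/s$ for $s\ge1/r$. By Cauchy--Schwarz, the average length of the part $s\le\sigma\le2s$ is at most $C(sr)^{\alpha/2}$. The part $\sigma\le2/r$ stays in a fixed compact set. Summing dyadically, we find that the endpoint at $\sigma=1$ lies in $B(o,Cr^{\alpha/2})$ for at least half of the angles. These endpoints fill a set of $\mu$-measure at least $cr^k$, which gives the lower bound.
\end{proof}

\section{Symmetric hypersurfaces}\label{sec:hyp}
We now return to~($\star$), with $f$ as in Theorem~A. Set $F:=z_0\dots z_n-f$ and $G:=S_{n+1}$. This group preserves $\Omega$ up to sign.

\subsection{The skeleton}
Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$, and $\one=\sum e_i$. The Newton polytope of $F$ at infinity is the convex hull $\Pi$ of $0$, $\one$ and the points $de_i$. Its support function is
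\[
  h(w)=\max\Bigl\{0,\ d\max_iw_i,\ \sum_iw_i\Bigr\}.
\]
Given $w$ with $\max w_i>0$, let $f_{d,w}$ be obtained from $f_d$ by setting to zero the variables for which $w_i$ is not maximal. The initial form of $F$ for the weight $w$ is
\[
  z_0\dots z_n,\qquad z_0\dots z_n-f_{d,w},\qquad\text{or}\qquad-f_{d,w},
\]
according as $\sum w_i$ is larger than, equal to, or smaller than $d\max w_i$. In the middle case some variable is missing from $f_{d,w}$, since $d\le n$. The zero set in the torus is then a graph, hence smooth and irreducible. In the last case it is smooth by admissibility.

Thus $F$ is convenient and nondegenerate at infinity. By a theorem of Broughton~\cite{Bro}, $M$ has the homotopy type of a bouquet of $n$-spheres; in particular it is connected. Set
\[
  \cB:=\Bigl\{w\in\R^{n+1}\Bigm|\sum_iw_i=d\max_iw_i\Bigr\}.
\]
This is the boundary of a simplicial cone, with facets $\tau_i:=\cB\cap\{w_i=\max_jw_j\}$. On $\cB$ we have $\max w_i\approx|w|$.
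\begin{lem}\label{lem:skel}
  The form $\Omega$ is a log volume form. The map $v\mapsto w:=(-v(z_i))_i$ is a homeomorphism of $\Sk(M)$ onto $\cB$ that is linear on cones. In particular, $k=n$.
\end{lem}
\begin{proof}
  Choose a regular projective subdivision of the normal fan of $\Pi$ that contains the cone $\{w\le0\}$. It defines a smooth toric compactification of $\C^{n+1}$. By nondegeneracy, the closure $X$ of $M$ is smooth and transverse to the orbits at infinity~\cite{Kho}. It meets such an orbit exactly when the corresponding initial form is not a monomial.

  The form $\Omega$ is the residue of $\frac{z_0\dots z_n}F\bigwedge_i\frac{dz_i}{z_i}$. Along the boundary divisor given by a primitive vector $w$, it therefore has order $h(w)-\sum w_i-1\ge-1$, with equality exactly when $w\in\cB$. The strata of the polar divisor thus correspond to the cones of the fan contained in $\cB$. There is a single stratum for each such cone, by the irreducibility noted above. The lemma follows.
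\end{proof}

\subsection{Pairing and symmetries}
Let $\cA:=\{m\in\N^{n+1}\mid\min_im_i=0\}$. Replacing $z_0\dots z_n$ by $f$ lowers degrees, so every $\theta\in\cO(M)$ can be written as $\theta=\sum_{m\in\cA}c_mz^m$. If $v\in\Sk(M)$ corresponds to $w\in\cB$, then
\[
  -v(\theta)\le\max_{c_m\ne0}\langle m,w\rangle.
\]
This inequality may be strict. For example, the leading terms of $\prod_{j\ne i}z_j$ and of a suitable multiple of $z_i^{d-1}$ cancel on the interior of $\tau_i$. The following result shows that symmetrization restores equality. Its proof is the transposition argument of~\cite[Lemmas~2.1 and~4.1]{HJMM}.
\begin{prop}\label{prop:sym}
  For all $v\in\Sk(M)$ and all nonzero sums $\theta=\sum_{m\in\cA}c_mz^m$, we have
  \[
    \max_{g\in G}\,\bigl(-v(\theta\circ g)\bigr)=\max_{g\in G}\max_{c_m\ne0}\langle m,gw\rangle.
  \]
\end{prop}
\begin{proof}
  By continuity, we may assume that $w$ lies in the interior of a facet, and that its coordinates span a $\Q$-vector space of dimension $n$. Both sides depend only on the orbit of $v$, so we may also assume that the maximum on the right is attained at $g=\mathrm{id}$. Say $w\in\tau_i$. It suffices to show that only one $m$ with $c_m\ne0$ maximizes $\langle m,w\rangle$, since then $-v(\theta)=\langle m,w\rangle$.

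  Suppose that $m\ne m'$ are both maximizers. The rational vectors orthogonal to $w$ are the multiples of $\one-de_i$. After possibly exchanging $m$ and $m'$, we thus have $m'=m+s(\one-de_i)$ with $s>0$. Then $m'_j>0$ for all $j\ne i$, and so $m'_i=0$. If $g$ is the transposition of $i$ and some $j\ne i$, then
  \[
    \langle m',gw\rangle-\langle m',w\rangle=m'_j(w_i-w_j)>0.
  \]
  This contradicts maximality.
\end{proof}

\subsection{Existence and holonomy}
\begin{proof}[Proof of Theorem~A]
  The average of $\langle m,gw\rangle$ over $g\in G$ is $\frac d{n+1}|m|\max_iw_i$. We have $\max_iw_i\approx|v|$ and $\deg\theta\le C\max_{c_m\ne0}|m|$, so Proposition~\ref{prop:sym} implies~($\dagger$). Theorem~B, with $k=n$, now gives the metric and its volume growth.

  Suppose $n\ge3$. Then $M$ is simply connected and $H^j(M,\C)=0$ for $0<j<n$. The form $\Omega$ has a nonzero integral over a small torus around a point where $n$ polar components meet. In particular, $\Omega$ is not exact, and $H^n(M,\C)\ne0$.

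  Let $M=\prod M_l$ be the de Rham decomposition into K\"ahler factors, of dimensions $n_l\ge1$. Each factor is Stein, so it has no cohomology above degree $n_l$. The K\"unneth formula gives $H^{n_l}(M_l,\C)\ne0$, and then $H^{n_l}(M,\C)\ne0$, for every $l$. Hence there is only one factor, and it is not flat.

  By Berger's classification, the holonomy group is $\SU(n)$ or $\Sp(n/2)$. In the second case, the parallel form $\Omega$ is a constant multiple of a power of a closed $2$-form. As $H^2(M,\C)=0$, this would make $\Omega$ exact.
\end{proof}

\section{Applications to Fano manifolds}\label{sec:rigid}
Let $(Y,B)$ be as in Corollary~C, and set $M:=Y\setminus B$. The divisor $B$ is reduced and irreducible, since $K_Y$ generates $\Pic Y$. Let $\Omega$ be the $n$-form with polar divisor $B$. As $(Y,B)$ is log canonical, $\Omega$ is a log volume form on the affine variety $M$, and $k\ge1$. We take for $X$ a log resolution of $(Y,B)$ that is an isomorphism over $M$.

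\subsection{Proof of Corollary~C}
Let $\theta\in\cO(M)$ be nonconstant, with a pole of order $m\ge1$ along $B$. Then $\deg\theta\le Cm$. By Theorem~B with trivial $G$, it suffices to prove that $-v(\theta)\ge cm|v|$ on $\Sk(M)$. We first consider integral points.
\begin{lem}\label{lem:int}
  If $v_y\in\Sk(M)$, with $y$ integral and nonzero, then $-v_y(\theta)\ge m$.
\end{lem}
\begin{proof}
  The valuation $v_y$ is a positive integer multiple of $\ord_E$, for a prime divisor $E$ over $Y$ along which $\Omega$ has a simple pole. This means that $\ord_EB$ equals the log discrepancy $A_Y(E)$ of $E$ over $Y$. The pencil $\cM\subset|-mK_Y|$ spanned by $mB$ and $mB+\divi\theta$ has no fixed components. Superrigidity gives
  \[
    m(A_Y(E)-1)\ge\ord_E\cM=mA_Y(E)+\min\{0,\ord_E\theta\},
  \]
  so $\ord_E\theta\le-m$.
\end{proof}
To pass to real weights we need a Lipschitz estimate of the type proved in~\cite{BFJ}. We include a direct argument.
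\begin{lem}\label{lem:lip}
  On each cone of $\Sk(M)$, the function $y\mapsto v_y(\theta)$ is Lipschitz with constant $Cm$, where $C$ is independent of $\theta$.
\end{lem}
\begin{proof}
  Choose rational functions $t_1,\dots,t_n$ that are local coordinates at a point of the corresponding stratum, and that include equations for the components of $D$ containing it. Then $v_y$ is monomial on $\C(t)$, and $\C(X)$ is a finite extension of $\C(t)$.

  The anticanonical ring of $Y$ is finitely generated, so $\theta$ is a polynomial of degree at most $Cm$ in fixed generators of $\cO(M)$. Multiplication by each generator is given by a fixed matrix over $\C(t)$. Clearing denominators in the characteristic polynomial of $\theta$, we obtain a relation $\sum_ja_j(t)\theta^j=0$, with $a_j\in\C[t]$ of degree at most $Cm$.

  For each $y$, two nonzero terms of this relation have the same value, so
  \[
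    v_y(\theta)=\frac{v_y(a_i)-v_y(a_j)}{j-i}
  \]
  for some $i<j$. Thus $y\mapsto v_y(\theta)$ is a continuous selection among finitely many $Cm$-Lipschitz functions on a convex set, and the lemma follows.
\end{proof}
Now fix $\e\in(0,1)$ with $C\e\le\frac12$, and let $v_y\in\Sk(M)$ with $|y|=1$. By Dirichlet's approximation theorem there are an integer $1\le q\le q_0(\e)$ and an integral point $\tilde y$ of the same cone such that $|qy-\tilde y|<\e$. Since $|qy|\ge1$, we have $\tilde y\ne0$. The two lemmas give
\[
  -q\,v_y(\theta)\ge-v_{\tilde y}(\theta)-Cm\e\ge m/2.
\]
Hence $-v_y(\theta)\ge m/(2q_0)$, which completes the proof of Corollary~C.

\subsection{An example with maximal boundary}
\begin{exam}\label{exam:cusp}
  Let $n\ge3$, and consider
  \[
    Y=\{z_0z_1\dots z_n+z_1^{n+1}+\dots+z_n^{n+1}+t\,g(z,t)=0\}\subset\P^{n+1},\qquad B=Y\cap\{t=0\},
  \]
  where $g$ is a general form of degree $n$. The only singular point of $B$ is $[1:0:\dots:0]$, and $Y$ is smooth by Bertini's theorem. Near this point, $z_1,\dots,z_n$ are coordinates on $Y$, in which $B$ is defined by $z_1\dots z_n+\sum z_i^{n+1}$. This germ is Newton nondegenerate, and $(1,\dots,1)$ is a vertex of its Newton polyhedron. A toric resolution, as in Lemma~\ref{lem:skel}, shows that $(Y,B)$ is log canonical and that $k=n$. Thus $Y\setminus B$ has maximal boundary, and carries a complete Calabi--Yau metric with volume growth of order $n$. No symmetry is imposed on $g$.
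\end{exam}

\end{document}
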